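\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\sig}{\sigma}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[One-dimensional spin glasses]{Absence of phase transitions for one-dimensional spin glasses with summable interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

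\begin{abstract}
We show that for every $\alpha>1$ and at every temperature, the Ising spin glass on $\bbZ$ with couplings $J_{xy}|x-y|^{-\alpha}$ almost surely has a unique Gibbs measure. Boundary conditions are allowed to depend on the couplings. For sub-Gaussian couplings we also prove that the quenched pressure is infinitely differentiable, that the two-point function has the same order as the interaction, and that the magnetization obeys a quenched CLT. Uniqueness and smoothness at all temperatures were known for $\alpha>3/2$. Both hold, in fact, for every non-increasing summable profile, and for uniqueness summability cannot be dropped.
\end{abstract}

\section{Introduction}
A one-dimensional spin system has no phase transition when the interaction energy across a cut is bounded \cite{Ru}. For a pair interaction of strength $|x-y|^{-\alpha}$ this means $\alpha>2$. Dyson \cite{Dy} showed that the ferromagnet does have a phase transition when $1<\alpha<2$.

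In a spin glass the couplings are $J_{xy}|x-y|^{-\alpha}$, where the $J_{xy}$ are independent and centered. Cancellations make the range effectively shorter, and the free energy exists already for $\alpha>1/2$ \cite{KS}. For a fixed spin configuration the energy across a cut has variance of order $\sum_r r^{1-2\alpha}$, which is finite exactly when $\alpha>1$. Kotliar, Anderson and Stein \cite{KAS} predicted that there is no phase transition in this range. However, spins which are adapted to the couplings can give two adjacent intervals of length $\ell$ an interaction energy of order $\ell^{3/2-\alpha}$. This fact has divided the rigorous theory into two parts.

For $\alpha>3/2$, Khanin \cite{Kh} proved almost sure uniqueness of the Gibbs measure, and Cassandro, Olivieri and Tirozzi \cite{COT} proved that the free energy is $C^\infty$. For $1<\alpha\leq 3/2$ the known results are of a weaker kind. Van Enter and van Hemmen \cite{EH} excluded, in a weak sense, breaking of the spin-flip symmetry. Campanino, Olivieri and van Enter \cite{COE} proved that boundary conditions chosen \emph{independently of the couplings} lead to a single limiting state, and obtained clustering estimates for it. This property is called weak uniqueness \cite{vE}, and it does not imply uniqueness. Indeed, for $1/2<\alpha\leq1$ weak uniqueness holds at high temperature \cite{FZ}, while Gandolfi, Newman and Stein \cite{GNS} used coupling-dependent boundary conditions to construct uncountably many Gibbs states at every temperature. To our knowledge, both uniqueness and smoothness of the free energy at low temperature have remained open for $1<\alpha\leq3/2$.

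In this paper we settle both questions. We prove uniqueness for every non-increasing summable profile, assuming only that the couplings have a second moment (Theorem \ref{UNIQ}). For sub-Gaussian couplings we show that truncated correlations of all orders are summable and we find the exact order of the two-point function (Theorem \ref{CUM}). From this we deduce smoothness of the pressure (Theorem \ref{SMOOTH}) and a quenched central limit theorem (Theorem \ref{CLT}).

Our use of blocks is in the spirit of Hafouta's work \cite{Ha} on limit theorems for random non-uniformly expanding maps. There, loss of memory is first extracted from the times at which a random control variable is not too large. Iterates are then joined into blocks, which turns slow convergence into geometric convergence in the number of blocks. Finally, perturbation theory is applied to the block system. A spin glass on the half-line is also described by random transfer operators, with the potential $h\sig_1+\beta\sum_{y>1}J_{1y}(y-1)^{-\alpha}\sig_1\sig_y$ on the full shift. This potential is far from H\"older continuous, and the projective diameter estimates on which \cite{Ha} relies are not available. Our proof also has three steps, with different estimates in each of them.

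\medskip
\paragraph{\textbf{Outline of the proof}.}
In the first step the control variable $S_n$ bounds the relative entropy, on $[-2^n,2^n]$, between an \emph{arbitrary} Gibbs measure and the measure with free boundary conditions. Bounded relative entropy is a classical route to uniqueness \cite{BLP,EH}. The new point is how to bound it without taking a supremum over spin configurations. A measure can give the boundary energy a large value only by paying about the square of that value in entropy at a larger scale. Since entropy grows at most like the volume, this forces $\sup_n\bbE S_n<\infty$. Hence $S_n$ returns infinitely often to a bounded set, and at those scales all Gibbs measures overlap. This gives uniqueness, and so loss of memory, although with no rate.

In the second step we join sites into blocks which are long enough that a chain of three interactions between neighboring blocks has a small integral. The interactions between all other pairs of blocks are then small too. In both cases smallness holds only after averaging over the couplings.

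In the third step we expand around independent blocks. Renormalization by blocks in one dimension goes back to \cite{CO,COT}. As in the high temperature expansions of \cite{Be,FZ,DKP}, we expand replicated correlation functions and not the logarithm of the partition function, so that estimates in the mean suffice.

\section{Preliminaries and main results}
\subsection{Uniqueness of the Gibbs measure}
Let $J=(J_{xy})$ be iid random variables indexed by the unordered pairs of distinct integers. We write $\bbP$, $\bbE$ and $\|\cdot\|_q$ for probability, expectation and the $L^q$ norm with respect to $J$. Let $\phi:\bbN\to[0,\infty)$, where $\bbN=\{1,2,\dots\}$.

\begin{assumption}\label{A1}
We have $\bbE J_{xy}=0$ and $\bbE J_{xy}^2\leq1$. The function $\phi$ is non-increasing and $\sum_r\phi(r)<\infty$.
\end{assumption}

The main example is $\phi(r)=r^{-\alpha}$ with $\alpha>1$. For $\beta,h\in\bbR$ set
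$$
\xi_{xy}=\beta\phi(|x-y|)J_{xy},\qquad R_x=|h|+\sum_{y\neq x}|\xi_{xy}|.
$$
Then $\bbE R_x<\infty$, and we work on the event that all the $R_x$ are finite. Let $\bbT$ be either $\bbZ$ or $\bbN$. For a finite set $\La\subset\bbT$ and $\eta\in[-1,1]^{\bbT\setminus\La}$ define a probability measure on $\{-1,1\}^\La$ by
$$
\mu_\La^\eta(\sig)=\frac1{Z_\La^\eta}\exp\Big(\sum_{\{x,y\}\subset\La}\xi_{xy}\sig_x\sig_y+h\sum_{x\in\La}\sig_x+\sum_{x\in\La,\ y\in\bbT\setminus\La}\xi_{xy}\sig_x\eta_y\Big).
$$
When $\eta=0$ (free boundary conditions) we write $\mu_\La$ and $Z_\La$. A \emph{Gibbs measure} is a probability measure on $\{-1,1\}^\bbT$ under which, for every finite $\La$, the conditional law of the spins in $\La$ given the spins $\eta$ outside $\La$ is $\mu_\La^\eta$. Let $\cG$ be the set of Gibbs measures. We use two standard facts.

\begin{itemize}
\item[(G1)] If $\La_N\uparrow\bbT$ and the $\eta_N$ are arbitrary, then every weak limit point of $\mu_{\La_N}^{\eta_N}$ belongs to $\cG$. This holds because $\mu_\La^\eta$ is continuous in $\eta$. In particular $\cG\neq\emptyset$.
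\item[(G2)] If $\cG$ has more than one element, then it contains two mutually singular measures \cite[Theorems 7.7 and 7.26]{Ge}.
\end{itemize}

\begin{theorem}\label{UNIQ}
Let Assumption \ref{A1} hold, let $\bbT$ be $\bbZ$ or $\bbN$, and let $\beta,h\in\bbR$. Then almost surely $\cG$ consists of a single measure $\mu$, and for every function $f$ of finitely many spins,
$$
\lim_{\La\uparrow\bbT}\ \sup_\eta|\mu_\La^\eta(f)-\mu(f)|=0.
$$
\end{theorem}

The exceptional null set may depend on $(\beta,h)$. If $\sum\phi(r)=\infty$ and $\sum\phi(r)^2<\infty$, then $\mu_\La^\eta$ is no longer defined for every $\eta$, and the exotic Gibbs states of \cite{GNS} appear. Thus summability is the exact threshold for uniqueness among non-increasing profiles.

\subsection{Correlations, smoothness and the CLT}
In the remaining results $\mu$ is the Gibbs measure on $\bbZ$. We add an assumption which covers standard Gaussian and symmetric $\pm1$ couplings.

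\begin{assumption}\label{A2}
$\bbE e^{tJ_{xy}}\leq e^{t^2/2}$ for all real $t$.
\end{assumption}

Denote by $\kappa_\lambda(x_1,\dots,x_n)$ the joint cumulant of $\sig_{x_1},\dots,\sig_{x_n}$ under a measure $\lambda$. In particular $\kappa_\lambda(x,y)$ is the covariance.

\begin{theorem}\label{CUM}
Let Assumptions \ref{A1} and \ref{A2} hold and let $1\leq q<\infty$.

(i) For every $n\geq2$ and every compact $\cK\subset\bbR^2$ there is $C$ such that for all $(\beta,h)\in\cK$,
$$
\sup_{x_1}\sum_{x_2,\dots,x_n}\|\kappa_\lambda(x_1,\dots,x_n)\|_q\leq C.
$$
Here $\lambda$ is either $\mu$, or $\mu_\La$ for any finite interval $\La$ (in which case $x_i\in\La$).

(ii) Suppose also that $\phi>0$, that $\sup_r\phi(r)/\phi(2r)<\infty$, that $\beta\neq0$ and that $\bbE J_{xy}^2>0$. Then there are $c,C>0$ such that for all $x\neq y$,
$$
c\,\phi(|x-y|)\leq\|\kappa_\mu(x,y)\|_q\leq C\phi(|x-y|).
$$
\end{theorem}

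\begin{theorem}\label{SMOOTH}
Under Assumptions \ref{A1} and \ref{A2} the quenched pressure
$$
P(\beta,h)=\lim_{N\to\infty}N^{-1}\bbE\log Z_{[1,N]}
$$
exists and is infinitely differentiable on $\bbR^2$.
\end{theorem}

\begin{theorem}\label{CLT}
Let Assumptions \ref{A1} and \ref{A2} hold, fix $\beta,h$ and set $M_N=\sum_{x=1}^N\sig_x$. Then $\chi:=\sum_y\bbE\kappa_\mu(0,y)>0$. For almost every $J$, the law of $N^{-1/2}(M_N-\mu(M_N))$ under $\mu$ converges to the centered normal law with variance $\chi$.
\end{theorem}

\section{Auxiliary results: averaging over couplings and summing over trees}
For disjoint sets $A,B\subset\bbZ$ put
$$
v(A,B)=\beta^2\sum_{x\in A,\,y\in B}\phi(|x-y|)^2,\qquad V=2\beta^2\sum_{r\geq1}r\phi(r)^2.
$$
By monotonicity $r\phi(r)\leq\sum_i\phi(i)$, so $V<\infty$. At most $2r$ pairs at distance $r$ join an interval $I$ to its complement. Hence
\begin{equation}\label{cut}
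v(I,\bbZ\setminus I)\leq V\quad\text{for every interval }I.
\end{equation}

\begin{lemma}\label{Lind}
Let $\rho$ be a probability measure on a finite set and let $g_1,\dots,g_N$ be real functions on this set with $|g_i|\leq c_i$. If $X_1,\dots,X_N$ are independent, centered and square integrable, then
$$
0\leq\bbE\log\rho\big(e^{\sum_iX_ig_i}\big)\leq\tfrac12\sum_ic_i^2\,\bbE X_i^2.
$$
\end{lemma}
\begin{proof}
Regard the logarithm as a function $\Psi$ of $X_i$, with the other variables fixed. Then $\Psi'$ and $\Psi''$ are the mean and the variance of $g_i$ under some probability measure. Thus $|\Psi'|\leq c_i$ and
$$
0\leq\Psi(X_i)-\Psi(0)-X_i\Psi'(0)\leq\tfrac12c_i^2X_i^2.
$$
The linear term has mean zero. Now replace the $X_i$ by $0$ one at a time.
\end{proof}

\begin{lemma}\label{Dens}
Let Assumption \ref{A2} hold and let $\rho$ be a non-random probability measure on a finite set. Let $W=\sum\xi_{xy}g_{xy}$ be a finite sum over distinct pairs, where the $g_{xy}$ are non-random real functions with $|g_{xy}|\leq n$. Suppose that $v:=\beta^2\sum\phi(|x-y|)^2\leq V$, where the sum is over the same pairs. Put $D=e^W/\rho(e^W)$. Then at every point $s$,
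$$
\bbE D(s)^t\leq e^{2n^2t^2v}\quad(|t|\geq1),\qquad\|D(s)-1\|_p\leq C\sqrt v\quad(p\geq1).
$$
The constant $C$ depends only on $n$, $p$ and an upper bound for $V$.
\end{lemma}
\begin{proof}
For $|t|\geq1$ the function $u\mapsto u^{-t}$ is convex on $(0,\infty)$. By Jensen's inequality,
$$
D(s)^t\leq\int e^{t(W(s)-W(s'))}\,d\rho(s').
$$
The first bound follows from independence and Assumption \ref{A2}. For the second we may assume $v>0$. Applying the first bound with $\pm t$, where $t=\max(1,v^{-1/2})$, gives $\bbE e^{t|\log D(s)|}\leq2e^{2n^2\max(1,V)}$. Hence $\|\log D(s)\|_{2p}\leq C/t\leq C\sqrt v$. To conclude, use $|D-1|\leq(1+D)|\log D|$, the Cauchy--Schwarz inequality and the first bound with $t=2p$.
\end{proof}

Next, let $\psi:\bbN\to[0,\infty)$. For a finite non-empty $\Ga\subset\bbZ$ define
$$
t_\psi(\Ga)=\sum_T\prod_{\{j,k\}\in T}\psi(|j-k|),
$$
where $T$ runs over the trees with vertex set $\Ga$.

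\begin{lemma}\label{Trees}
If $\sum_i\psi(i)\leq2$, then for all $m\geq1$ and $j\neq k$,
$$
\sum_{\Ga\ni j,\ |\Ga|=m}t_\psi(\Ga)\leq11^m,\qquad
\sum_{\Ga\ni j,k,\ |\Ga|=m}t_\psi(\Ga)\leq m\,11^m\sup_{i\geq|j-k|/m}\psi(i).
$$
\end{lemma}
\begin{proof}
There are $m^{m-2}$ trees on $\{1,\dots,m\}$. For each of them, place vertex $1$ at $j$ and sum over the positions of the other vertices, starting from the leaves. Each summation contributes at most $4$. So the first sum is at most $4^{m-1}m^{m-2}/(m-1)!\leq(4e)^m\leq 11^m$.

For the second sum, also place vertex $2$ at $k$. One of the fewer than $m$ edges on the path from $1$ to $2$ has length at least $|j-k|/m$. Bound its weight by the supremum and remove it. What remains is two trees with fixed roots, which contribute at most $4^{m-2}$. Finally, $m^{m-2}/(m-2)!\leq e^m$.
\end{proof}

\section{Entropy estimates and loss of memory: proof of Theorem \ref{UNIQ}}
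Only Assumption \ref{A1} is used in this section. We may assume that $V>0$, since otherwise the spins are independent. Denote relative entropy by $H(\cdot|\cdot)$. Recall that it is jointly convex, and that for probability measures $\nu,\rho$ on a finite set, a function $f$ and $t>0$,
\begin{equation}\label{DV}
\nu(f)\leq t^{-1}\big(H(\nu|\rho)+\log\rho(e^{tf})\big).
\end{equation}

\subsection{The control variable}
For $n\geq0$ let $\La_n=\bbT\cap[-2^n,2^n]$, and let $m^n_x=\mu_{\La_n}(\sig_x)$ for $x\in\La_n$. For $k>n$ let $A_k=\La_k\setminus\La_{k-1}$ and define
$$
U_{n,k}(\sig)=\sum_{x\in\La_n,\ y\in A_k}\xi_{xy}(\sig_x-m_x^n)\sig_y,\qquad U_n=\sum_{k>n}U_{n,k},\qquad S_n=\sup_{\nu\in\cG}\nu(U_n).
$$
We have
\begin{equation}\label{apriori}
\sum_{k>n}\sup_\sig|U_{n,k}(\sig)|\leq2\sum_{x\in\La_n}R_x,\quad\text{and hence}\quad\bbE|S_n|\leq C2^n.
\end{equation}
In particular $U_n$ is continuous. The variable $S_n$ is measurable. Indeed, by (G1) and the definition of $\cG$ it equals $\inf_N\sup_\eta\mu_{\La_N}^\eta(U_n(\cdot,\eta))$, where $\eta$ runs over a countable dense set of $\pm1$ configurations.

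\begin{lemma}\label{Ent}
Let $\nu\in\cG$ and let $\nu_n$ be its marginal on $\La_n$. Then
$$
H(\nu_n|\mu_{\La_n})+H(\mu_{\La_n}|\nu_n)\leq\nu(U_n)\leq S_n.
$$
\end{lemma}
\begin{proof}
Put $G_\eta(\sig)=\sum_{x\in\La_n,\,y\in\bbT\setminus\La_n}\xi_{xy}\sig_x\eta_y$. The density of $\mu_{\La_n}^\eta$ with respect to $\mu_{\La_n}$ is proportional to $e^{G_\eta}$. Therefore
$$
H(\mu_{\La_n}^\eta|\mu_{\La_n})+H(\mu_{\La_n}|\mu_{\La_n}^\eta)=\mu_{\La_n}^\eta(G_\eta)-\mu_{\La_n}(G_\eta)=\mu_{\La_n}^\eta(U_n(\cdot,\eta)).
$$
Integrate with respect to $d\nu(\eta)$. The right hand side gives $\nu(U_n)$. Since $\nu_n=\int\mu_{\La_n}^\eta\,d\nu(\eta)$, the lemma follows by convexity.
\end{proof}

\subsection{A self-improving estimate}
Set $v_{n,k}=v(\La_n,A_k)$.

\begin{lemma}\label{Laplace}
For $k>n$ and $t>0$ we have $\bbE\log\mu_{\La_k}(e^{tU_{n,k}})\leq V+4t^2v_{n,k}$.
\end{lemma}
\begin{proof}
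Let $\rho=\mu_{\La_n}\otimes\mu_{\La_k\setminus\La_n}$ and $W=\sum_{x\in\La_n,\,y\in\La_k\setminus\La_n}\xi_{xy}\sig_x\sig_y$. Then
$$
\log\mu_{\La_k}(e^{tU_{n,k}})=\log\rho(e^{W+tU_{n,k}})-\log\rho(e^W).
$$
Both $\rho$ and the $m_x^n$ are independent of the couplings which appear in $W$. We can thus apply Lemma \ref{Lind} conditionally on all the other couplings. It shows that $\bbE\log\rho(e^W)\geq0$. In $W+tU_{n,k}$ the coefficient of $\xi_{xy}$ is bounded by $1+2t$ if $y\in A_k$, and by $1$ otherwise. Since $\frac12(1+2t)^2\leq1+4t^2$, the result follows from Lemma \ref{Lind} and \eqref{cut}.
\end{proof}

\begin{proposition}\label{Bounded}
$\sup_n\bbE S_n<\infty$.
\end{proposition}
\begin{proof}
Let $u_n=\bbE S_n+V$, and note that $S_n\geq0$ by Lemma \ref{Ent}. Fix $n$. The function $U_{n,k}$ depends only on the spins in $\La_k$. By \eqref{DV} and Lemma \ref{Ent}, for any numbers $t_k>0$ and every $\nu\in\cG$,
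$$
\nu(U_{n,k})\leq Q_k:=t_k^{-1}\big(S_k+\log\mu_{\La_k}(e^{t_kU_{n,k}})\big).
$$
The variable $Q_k$ does not depend on $\nu$, and so $S_n\leq\sum_{k>n}Q_k$. Here we omit the indices with $v_{n,k}=0$, for which $U_{n,k}=0$. As $Q_k\geq-\sup|U_{n,k}|$, the bound \eqref{apriori} allows us to take expectations term by term. Lemma \ref{Laplace} gives $\bbE Q_k\leq u_k/t_k+4t_kv_{n,k}$. Choosing $t_k=\frac12(u_k/v_{n,k})^{1/2}$ we obtain
\begin{equation}\label{rec}
u_n\leq V+4\sum_{k>n}\sqrt{v_{n,k}\,u_k}.
\end{equation}

We have $v_{n,n+1}\leq V$. For $k\geq n+2$ the distance between $\La_n$ and $A_k$ is at least $2^{k-2}$, while $|\La_n|\leq2^{n+2}$ and $|A_k|\leq2^k$. Thus $2^{k-n}v_{n,k}\leq4\beta^24^k\phi(2^{k-2})^2$. Since $\phi$ is non-increasing and summable,
$$
\Theta:=\sup_n\sum_{k>n}\sqrt{2^{k-n}v_{n,k}}\leq\sqrt{2V}+2|\beta|\sum_{k\geq2}2^k\phi(2^{k-2})<\infty.
$$

Now define $\Phi_n=\sup_{k\geq n}2^{n-k}u_k$, which is finite by \eqref{apriori}. Substituting $u_k\leq2^{k-n}\Phi_n$ in \eqref{rec} gives $u_n\leq V+4\Theta\sqrt{\Phi_n}$ for every $n$. For $k\geq n$ we also have $\Phi_k\leq2^{k-n}\Phi_n$, and therefore
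$$
2^{n-k}u_k\leq2^{n-k}\big(V+4\Theta\sqrt{2^{k-n}\Phi_n}\big)\leq V+4\Theta\sqrt{\Phi_n}.
$$
Taking the supremum over $k$ yields $\Phi_n\leq V+4\Theta\sqrt{\Phi_n}$. Hence $u_n\leq\Phi_n\leq2V+16\Theta^2$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{UNIQ}}
By Proposition \ref{Bounded} and Fatou's lemma, $\liminf_nS_n<\infty$ almost surely. Fix $J$ with this property and suppose that $\cG$ has more than one element. By (G2) there are mutually singular $\nu,\nu'\in\cG$. Given $\delta\in(0,1)$, choose an event $E$ which depends on finitely many spins and satisfies $\nu(E)\leq\delta$ and $\nu'(E^c)\leq\delta$.

For every large $n$, either $\mu_{\La_n}(E)\geq\frac12$ or $\mu_{\La_n}(E^c)\geq\frac12$. In the first case, restricting both measures to the partition $\{E,E^c\}$ gives
$$
H(\mu_{\La_n}|\nu_n)\geq\tfrac12\log(1/\delta)-\log2.
$$
In the second case the same holds with $\nu'$. By Lemma \ref{Ent}, $\liminf_nS_n\geq\frac12\log(1/\delta)-\log2$. This is impossible for small $\delta$, so $\cG$ is a singleton. The uniform convergence in the theorem follows from (G1) and compactness. \qed

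\section{The block system and a perturbative argument}
From now on Assumptions \ref{A1} and \ref{A2} are in force. In this section we fix $n\geq2$, $q\geq1$ and a compact set $\cK\subset\bbR^2$. We put $p=2q$ and $\bar\beta=\max_\cK|\beta|$, and we evaluate $V$ at $\bar\beta$. All estimates are uniform in $(\beta,h)\in\cK$.

\subsection{Loss of memory across a block}
Let $B$ be an interval with $|B|\geq2r$. Consider the joint law under $\mu_B$ of the first $r$ and the last $r$ spins. Let $\Delta_r(B)$ be the $\ell^1$ distance between this law and the product of its two marginals.

\begin{lemma}\label{Ends}
For every $r$ we have $\lim_{L\to\infty}\sup_\cK\sup_{|B|\geq L}\|\Delta_r(B)\|_p=0$.
\end{lemma}
\begin{proof}
Take $\bbT=\bbN$. For $\ell\geq r$ let $o(\ell)$ be the supremum over $\eta,\eta'$ of the $\ell^1$ distance between the marginals of $\mu_{[1,\ell]}^\eta$ and $\mu_{[1,\ell]}^{\eta'}$ on $[1,r]$. Conditioning on the spin at $\ell+1$ shows that $o(\ell+1)\leq o(\ell)\leq2$. By Theorem \ref{UNIQ}, $o(\ell)\to0$ almost surely for each $(\beta,h)$. Moreover, $o(\ell)$ is almost surely continuous in $(\beta,h)$. Dominated convergence and Dini's theorem now show that $\|o(\ell)\|_p\to0$ uniformly on $\cK$.

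By stationarity we may assume that $B=[1,|B|]$, with $|B|\geq L\geq2r$. Under $\mu_B$ the law of the first $r$ spins is a mixture of marginals of the measures $\mu_{[1,L-r]}^\eta$. The same is true of their conditional law given the last $r$ spins. Hence $\Delta_r(B)\leq o(L-r)$.
\end{proof}

\subsection{Joining sites into blocks}
Let $L\geq2$ and let $\La$ be an interval with $|\La|\geq L$. Divide it into consecutive intervals $B_1,\dots,B_M$ with lengths in $[L,2L)$, which we call blocks. A \emph{bond} is a pair $b=\{j,k\}$ of distinct block indices, and its length is $|b|=|j-k|$. A bond is \emph{short} if $|b|=1$ and \emph{long} otherwise.

We work with $n$ copies $s=(\sig^1,\dots,\sig^n)$ of the spin configuration, and we write $s_j$ for the restriction of $s$ to $B_j$. Let $\rho_j=\mu_{B_j}^{\otimes n}$ and $\rho=\bigotimes_j\rho_j$. For $b=\{j,k\}$ put $v_b=v(B_j,B_k)$ and
$$
W_b(s)=\sum_{x\in B_j,\,y\in B_k}\xi_{xy}\sum_{a=1}^n\sig_x^a\sig_y^a,\qquad D_b=\frac{e^{W_b}}{\rho(e^{W_b})},\qquad F_b=D_b-1.
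$$
Then $\mu_\La^{\otimes n}$ has density $\Xi^{-1}\prod_bD_b$ with respect to $\rho$, where $\Xi=\rho(\prod_bD_b)$.

Let $\cF_0$ be generated by the couplings inside the blocks, and write $\|X\|'=\bbE[|X|^p\,|\,\cF_0]^{1/p}$. The measure $\rho$ is $\cF_0$-measurable. Given $\cF_0$, the functions $D_b$ depend on disjoint families of couplings and so they are independent. By Lemma \ref{Dens} there is a constant $C_0\geq1$, which does not depend on $L$ or $\La$, such that for every $s$,
\begin{equation}\label{Fb}
\|F_b(s)\|'\leq C_0\min(1,\sqrt{v_b}).
\end{equation}

Short bonds are not small, however large $L$ is. The next lemma shows that three of them in a row are. For four consecutive indices $Q=\{j,\dots,j+3\}$ define
$$
T_Q(s_j,s_{j+3})=\iint F_{\{j,j+1\}}F_{\{j+1,j+2\}}F_{\{j+2,j+3\}}\,d\rho_{j+1}\,d\rho_{j+2},\qquad
\tau_Q=\max_{s_j,\,s_{j+3}}\|T_Q(s_j,s_{j+3})\|'.
$$
The variable $\tau_Q$ depends only on the couplings inside the four blocks of $Q$.

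\begin{lemma}\label{Triple}
For every $\ve>0$ and all sufficiently large $L$ we have $\|\tau_Q\|_p\leq\ve$ for all $\La$ and $Q$.
\end{lemma}
\begin{proof}
Constants in this proof do not depend on $L$ or on the integer $r\leq L/2$. For a short bond $b$, let $W_b^r$ be the part of $W_b$ in which both $x$ and $y$ are among the $r$ sites of their block closest to the cut between the two blocks. Define $D_b^r$ and $F_b^r$ from $W_b^r$ as above. They also satisfy $\|F_b^r(s)\|'\leq C_0$, after increasing $C_0$ if necessary. We have
$$
D_b=D_b^r\tilde D,\qquad\text{where}\quad\tilde D=\frac{e^{W_b-W_b^r}}{\rho(D_b^r\,e^{W_b-W_b^r})}.
$$
Every pair in $W_b-W_b^r$ is at distance greater than $r$. Apply Lemma \ref{Dens} to $\tilde D$ and the measure $D_b^r\rho$, conditionally on $\cF_0$ and on the couplings in $W_b^r$. This gives
$$
\|F_b(s)-F_b^r(s)\|'\leq C\gamma_r,\qquad\gamma_r^2=\sum_{i>r}i\phi(i)^2.
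$$
Let $T_Q^r$ be defined like $T_Q$, with $F^r$ in place of $F$. By conditional independence of the three bonds and Minkowski's inequality, $\|T_Q-T_Q^r\|'\leq C\gamma_r$ for all $s_j,s_{j+3}$.

Consider the integrand of $T_Q^r$ as a function of $(s_{j+1},s_{j+2})$. Its first factor depends only on the first $r$ sites of $B_{j+1}$. Its second factor depends only on the last $r$ sites of $B_{j+1}$ and the first $r$ sites of $B_{j+2}$. Its third factor depends only on the last $r$ sites of $B_{j+2}$.

In each of these two blocks, replace the joint law of the two ends by the product of its marginals. The integral then splits into three factors, and the middle one is $\rho(F^r_{\{j+1,j+2\}})=0$. The replacement changes the measure by an $\cF_0$-measurable signed measure whose $\ell^1$ norm is at most $n(\Delta_r(B_{j+1})+\Delta_r(B_{j+2}))$. Minkowski's inequality therefore yields
$$
\tau_Q\leq C\gamma_r+C_0^3\,n\big(\Delta_r(B_{j+1})+\Delta_r(B_{j+2})\big).
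$$
Since $\gamma_r\to0$, it remains to take $r$ large and then to apply Lemma \ref{Ends}.
\end{proof}

\subsection{Expansion around independent blocks}
\begin{proposition}\label{Exp}
There are $L\geq2$, $C>0$ and a function $\psi$ with $\psi(1)=1$, $\sum_i\psi(i)\leq2$ and $\psi(i)\leq C\phi(i)$ for $i\geq2$, such that the following holds. For every interval $\La$ with $|\La|\geq L$ and all $x_1,\dots,x_n\in\La$,
$$
\|\kappa_{\mu_\La}(x_1,\dots,x_n)\|_q\leq C\sum_{X\subset\Ga\subset\{1,\dots,M\}}22^{-|\Ga|}\,t_\psi(\Ga),
$$
where $X$ is the set of indices of the blocks which contain some $x_i$.
\end{proposition}

\begin{proof}
\emph{Step 1: an exact formula.} Let $\zeta=e^{2\pi\sqrt{-1}/n}$ and $Y_i=\sum_{a=1}^n\zeta^a\sig_{x_i}^a$. We use Cartier's formula (see \cite{Sy}),
$$
n\,\kappa_{\mu_\La}(x_1,\dots,x_n)=\mu_\La^{\otimes n}(Y_1\cdots Y_n).
$$
To check it, note that the joint cumulant of any $k$ of the $Y_i$ is $\sum_a\zeta^{ak}$ times the corresponding cumulant of spins. It therefore vanishes unless $k=n$, and the formula follows by writing the moment in terms of cumulants.

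Expand $\prod_b(1+F_b)$ as a sum over graphs on $\{1,\dots,M\}$. For each graph the $\rho$-integral factorizes over the connected components. A cyclic permutation of the $n$ copies preserves $\rho$ and each $F_b$, and it multiplies each $Y_i$ by the same primitive $n$-th root of unity. Hence a component which carries some but not all of the $Y_i$ has integral zero. Grouping the remaining graphs by the vertex set $\Ga$ of the component which contains $X$, we get
\begin{equation}\label{formula}
n\,\kappa_{\mu_\La}(x_1,\dots,x_n)=\sum_{\Ga\supset X}w(\Ga)\,\frac{\Xi_\Ga}{\Xi},
\end{equation}
where
$$
\Xi_\Ga=\rho\Big(\prod_{b\cap\Ga=\emptyset}D_b\Big),\qquad w(\Ga)=\sum_Gw_G,\qquad w_G=\rho\Big(Y_1\cdots Y_n\prod_{b\in G}F_b\Big),
$$
and $G$ runs over the connected graphs with vertex set $\Ga$. In what follows $m=|\Ga|$.

\emph{Step 2: the ratio.} Let $\rho_\Ga$ be the probability measure with density $\Xi_\Ga^{-1}\prod_{b\cap\Ga=\emptyset}D_b$ with respect to $\rho$. By Jensen's inequality,
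$$
\Big(\frac{\Xi_\Ga}{\Xi}\Big)^p=\rho_\Ga\Big(\prod_{b\cap\Ga\neq\emptyset}D_b\Big)^{-p}\leq\rho_\Ga\Big(\prod_{b\cap\Ga\neq\emptyset}D_b^{-p}\Big).
$$
The measure $\rho_\Ga$ does not depend on the couplings of the bonds which meet $\Ga$. We average over these couplings first, using independence and Lemma \ref{Dens}. Since $\sum_{b\cap\Ga\neq\emptyset}v_b\leq Vm$ by \eqref{cut}, we obtain
\begin{equation}\label{ratio}
\|\Xi_\Ga/\Xi\|_p\leq e^{2n^2pVm}.
\end{equation}

\emph{Step 3: the choice of $L$.} Fix $\ve\in(0,1)$ such that
\begin{equation}\label{eps}
C_0\,e^{2C_0+2n^2pV}\ve^{1/4}\leq1/22.
\end{equation}
Define $\psi(1)=1$ and $\psi(i)=2\ve^{-3}\bar\beta L\phi((i-1)L)$ for $i\geq2$. By monotonicity,
$$
\sum_{i\geq1}L\phi(iL)\leq L\phi(L)+\sum_{r>L}\phi(r),
$$
and this tends to $0$ as $L\to\infty$. We can thus fix $L\geq2$ such that $\sum_i\psi(i)\leq2$ and the conclusion of Lemma \ref{Triple} holds with this $\ve$. For $i\geq2$ we have $(i-1)L\geq i$, so $\psi(i)\leq C\phi(i)$. For a long bond, $\sqrt{v_b}\leq2\bar\beta L\phi((|b|-1)L)$. Hence \eqref{Fb} gives
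\begin{equation}\label{Fb2}
\|F_b(s)\|'\leq C_0\psi(|b|)\ \text{ if $b$ is short},\qquad\|F_b(s)\|'\leq\ve^3C_0\psi(|b|)\ \text{ if $b$ is long}.
\end{equation}

\emph{Step 4: the weights.} Let $G$ be a connected graph on $\Ga$ with $\ell$ long bonds. Removing the long bonds splits $G$ into at most $\ell+1$ strings of consecutive indices. Cut each string into disjoint groups of four consecutive indices, leaving at most three indices unused. This produces at least $(m-3(\ell+1))/4$ groups. Discard every group which meets $X$ or contains an endpoint of a long bond of $G$. At most $n+2\ell$ groups are discarded. The number $g$ of the remaining groups $Q_1,\dots,Q_g$ therefore satisfies
$$
g+3\ell\geq m/4-n-1.
$$

The two middle blocks of $Q_i$ appear in the integrand of $w_G$ only through the three short bonds inside $Q_i$. Integrating over them replaces these three bonds by $T_{Q_i}$. Given $\cF_0$, and for fixed spins in the other blocks, the $T_{Q_i}$ and the remaining $F_b$ are independent. Using $|Y_i|\leq n$, Minkowski's inequality, \eqref{Fb2} and $C_0\psi(1)\geq1$, we get
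$$
\|w_G\|'\leq n^n\ve^{3\ell}\prod_{i=1}^g\tau_{Q_i}\prod_{b\in G}C_0\psi(|b|).
$$
The $\tau_{Q_i}$ are independent because the groups are disjoint. By Lemma \ref{Triple},
$$
\|w_G\|_p\leq n^n\ve^{m/4-n-1}\prod_{b\in G}C_0\psi(|b|).
$$
Every connected graph contains a spanning tree, and $\prod_{b\subset\Ga}(1+C_0\psi(|b|))\leq e^{2C_0m}$. Summing over $G$ thus gives
\begin{equation}\label{weight}
\|w(\Ga)\|_p\leq n^n\ve^{-n-1}\big(C_0e^{2C_0}\ve^{1/4}\big)^mt_\psi(\Ga).
\end{equation}
Recall that $p=2q$. The proposition follows by applying the Cauchy--Schwarz inequality to each term in \eqref{formula} and using \eqref{ratio}, \eqref{weight} and \eqref{eps}.
\end{proof}

\section{Proof of Theorems \ref{CUM}, \ref{SMOOTH} and \ref{CLT}}
\subsection{Proof of Theorem \ref{CUM}}
By Theorem \ref{UNIQ}, $\mu_\La\to\mu$ almost surely as $\La\uparrow\bbZ$. Cumulants of a given order are uniformly bounded, so it is enough to prove the estimates for $\mu_\La$, uniformly in the interval $\La$. Let $L$ and $\psi$ be given by Proposition \ref{Exp}. The upper bounds are trivial when $|\La|<L$, so we assume $|\La|\geq L$.

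(i) Fix $x_1$. A set $\Ga$ with $m$ elements contains the indices of all the $x_i$ for at most $(2Lm)^{n-1}$ choices of $x_2,\dots,x_n$. By Proposition \ref{Exp} and Lemma \ref{Trees}, the sum in (i) is at most $C\sum_m(2Lm)^{n-1}2^{-m}<\infty$.

(ii) We begin with the upper bound. Let $x\in B_j$ and $y\in B_k$. The case $j=k$ is trivial because $\phi(2L)>0$. For $j\neq k$, Proposition \ref{Exp} and Lemma \ref{Trees} give
$$
\|\kappa_{\mu_\La}(x,y)\|_q\leq C\sum_{m\geq2}m2^{-m}\sup_{i\geq|j-k|/m}\psi(i).
$$
If $i\geq|j-k|/m$, then $|x-y|\leq4L|j-k|\leq4Lmi$. By the doubling condition there is a constant $d$ such that
$$
\psi(i)\leq C\phi(i)\leq C'm^d\phi(4Lmi)\leq C'm^d\phi(|x-y|).
$$
Summing over $m$ proves the upper bound.

For the lower bound let $p_{\pm\pm}$ be the probabilities of the four values of $(\sig_x,\sig_y)$ under $\mu_\La$. Each of them is at least $\frac14e^{-2(R_x+R_y)}$. Moreover,
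$$
\kappa_{\mu_\La}(x,y)=4(p_{++}p_{--}-p_{+-}p_{-+}),\qquad\log\frac{p_{++}p_{--}}{p_{+-}p_{-+}}=4\xi_{xy}+K,
$$
where $K$ does not depend on $J_{xy}$. Since $|u-u'|\geq\min(u,u')|\log(u/u')|$ for $u,u'>0$,
$$
|\kappa_{\mu_\La}(x,y)|\geq\tfrac14e^{-4(R_x+R_y)}|4\xi_{xy}+K|.
$$
The law of $J_{xy}$ is not a point mass, so there is $c_0>0$ such that $\bbP(|J_{xy}-u|\geq c_0)\geq c_0$ for all $u\in\bbR$. Choose $R$ such that $\bbP(R_x+R_y>R)\leq c_0/2$ for all $x,y$. Then with probability at least $c_0/2$ we have $|\kappa_{\mu_\La}(x,y)|\geq e^{-4R}|\beta|c_0\,\phi(|x-y|)$. \qed

\subsection{Proof of Theorem \ref{SMOOTH}}
Let $z_N=\bbE\log Z_{[1,N]}$. Lemma \ref{Lind} and \eqref{cut} give $0\leq z_{N+N'}-z_N-z_{N'}\leq V/2$, so $z_N/N$ has a finite limit. By the Arzel\`a--Ascoli theorem, it suffices to show that every partial derivative of $z_N$ is $O(N)$, uniformly on compact sets.

For $k+l\geq1$ the derivative $\partial_\beta^k\partial_h^l\log Z_{[1,N]}$ equals
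$$
\sum\ \prod_{i=1}^kJ_{x_iy_i}\phi(y_i-x_i)\cdot\operatorname{Cum}\big(\sig_{x_1}\sig_{y_1},\dots,\sig_{x_k}\sig_{y_k},\sig_{w_1},\dots,\sig_{w_l}\big).
$$
Here the sum is over sites in $[1,N]$ with $x_i<y_i$, and $\operatorname{Cum}$ is the joint cumulant under $\mu_{[1,N]}$. For fixed $N$ this expression is bounded by a polynomial in the $|J_{xy}|$, so we may differentiate under the expectation.

By the Leonov--Shiryaev formula \cite{LS}, the joint cumulant equals $\sum_\pi\prod_{I\in\pi}\kappa_I$. In this formula $\pi$ runs over partitions of the $2k+l$ variables $x_i,y_i,w_i$, and $\kappa_I$ is the joint cumulant of the spins indexed by $I$. Only those $\pi$ appear for which the following graph is connected: its vertices are the parts of $\pi$, and for each $i\leq k$ an edge joins the part containing $x_i$ to the part containing $y_i$.

Fix $\pi$ and apply H\"older's inequality with $q=3k+l$. The contribution of $\pi$ to the expectation is bounded in absolute value by
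$$
C\sum\ \prod_{i=1}^k\phi(y_i-x_i)\prod_{I\in\pi}\|\kappa_I\|_q.
$$
Choose a rooted spanning tree of the graph. For the edges outside the tree, bound $\phi$ by $\phi(1)$ and drop the condition $x_i<y_i$. Now remove the leaves one at a time. For a leaf $I$, first sum over all its variables except the one on its tree edge. This gives a bounded factor by Theorem \ref{CUM}(i). Then sum over that last variable, which gives a bounded factor because $\phi$ is summable. The root contributes $O(N)$. All these bounds are uniform on compact sets. \qed

\subsection{Proof of Theorem \ref{CLT}}
Let $\theta$ be the translation of the array $J$, which is ergodic. By uniqueness, translating $J$ translates $\mu$. Theorem \ref{CUM}(i) shows that
$$
K_n(J)=\sum_{x_2,\dots,x_n}|\kappa_\mu(0,x_2,\dots,x_n)|
$$
is integrable for every $n\geq2$. The $n$-th cumulant of $M_N$ is bounded in absolute value by $\sum_{x=1}^NK_n(\theta^xJ)$. By Birkhoff's theorem it is almost surely $O(N)$.

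Next, apply Birkhoff's theorem to $\sum_{|y|\leq r}\kappa_\mu(0,y)$ and to $\sum_{|y|>r}|\kappa_\mu(0,y)|$, and then let $r\to\infty$. This gives $N^{-1}\operatorname{Var}_\mu(M_N)\to\chi$ almost surely. Hence all the cumulants of $N^{-1/2}(M_N-\mu(M_N))$ converge to those of the normal law with variance $\chi$, and convergence in law follows by the method of moments.

It remains to show that $\chi>0$. For this we use a device from \cite{Ch}. Let
$$
f_x=h+\sum_{y\neq x}\xi_{xy}\sig_y,\qquad g_x=\sig_x-\tanh f_x,\qquad G_N=\sum_{x=1}^Ng_x.
$$
The conditional mean of $g_x$ given all the other spins is zero. Therefore $\mu(G_N)=0$ and
$$
\mu(G_NM_N)=\sum_{x=1}^N\mu(\cosh^{-2}f_x)\geq\sum_{x=1}^N\cosh^{-2}R_x.
$$
For $y\neq x$ the function $g_y$ differs by at most $|\xi_{xy}|$ from a function which does not depend on $\sig_x$. So $|\mu(g_xg_y)|\leq2|\xi_{xy}|$, and $\mu(G_N^2)\leq4N+2\sum_{x=1}^NR_x$. By the Cauchy--Schwarz inequality and Birkhoff's theorem,
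$$
\chi\geq\frac{(\bbE\cosh^{-2}R_0)^2}{4+2\,\bbE R_0}>0.
$$
The proof of Theorem \ref{CLT} is complete. \qed

\begin{thebibliography}{99}
\bibitem{Be} A. Berretti, Some properties of random Ising models, J. Stat. Phys. 38 (1985), 483--496.
\bibitem{BLP} J. Bricmont, J. L. Lebowitz and C.-E. Pfister, On the equivalence of boundary conditions, J. Stat. Phys. 21 (1979), 573--582.
\bibitem{COE} M. Campanino, E. Olivieri and A. C. D. van Enter, One dimensional spin glasses with potential decay $1/r^{1+\varepsilon}$. Absence of phase transitions and cluster properties, Comm. Math. Phys. 108 (1987), 241--255.
\bibitem{CO} M. Cassandro and E. Olivieri, Renormalization group and analyticity in one dimension: a proof of Dobrushin's theorem, Comm. Math. Phys. 80 (1981), 255--269.
\bibitem{COT} M. Cassandro, E. Olivieri and B. Tirozzi, Infinite differentiability for one-dimensional spin system with long range random interaction, Comm. Math. Phys. 87 (1982), 229--252.
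\bibitem{Ch} S. Chatterjee, Estimation in spin glasses: a first step, Ann. Statist. 35 (2007), 1931--1946.
\bibitem{DKP} H. von Dreifus, A. Klein and J. F. Perez, Taming Griffiths' singularities: infinite differentiability of quenched correlation functions, Comm. Math. Phys. 170 (1995), 21--39.
\bibitem{Dy} F. J. Dyson, Existence of a phase-transition in a one-dimensional Ising ferromagnet, Comm. Math. Phys. 12 (1969), 91--107.
\bibitem{vE} A. C. D. van Enter, One-dimensional spin glasses, uniqueness and cluster properties, J. Phys. A 21 (1988), 1781--1786.
\bibitem{EH} A. C. D. van Enter and J. L. van Hemmen, Absence of phase transitions in certain one-dimensional long-range random systems, J. Stat. Phys. 39 (1985), 1--13.
\bibitem{FZ} J. Fr\"ohlich and B. Zegarli\'nski, The high-temperature phase of long-range spin glasses, Comm. Math. Phys. 110 (1987), 121--155.
\bibitem{GNS} A. Gandolfi, C. M. Newman and D. L. Stein, Exotic states in long-range spin glasses, Comm. Math. Phys. 157 (1993), 371--387.
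\bibitem{Ge} H.-O. Georgii, Gibbs Measures and Phase Transitions, 2nd ed., de Gruyter, 2011.
\bibitem{Ha} Y. Hafouta, Spectral methods for limit theorems for random expanding transformations, arXiv preprint, 2023.
\bibitem{Kh} K. M. Khanin, Absence of phase transitions in one-dimensional long-range spin systems with random Hamiltonian, Theoret. and Math. Phys. 43 (1980), 445--449.
\bibitem{KS} K. M. Khanin and Ya. G. Sinai, Existence of free energy for models with long-range random Hamiltonians, J. Stat. Phys. 20 (1979), 573--584.
\bibitem{KAS} G. Kotliar, P. W. Anderson and D. L. Stein, One-dimensional spin-glass model with long-range random interactions, Phys. Rev. B 27 (1983), 602--605.
\bibitem{LS} V. P. Leonov and A. N. Shiryaev, On a method of calculation of semi-invariants, Theory Probab. Appl. 4 (1959), 319--329.
\bibitem{Ru} D. Ruelle, Statistical mechanics of a one-dimensional lattice gas, Comm. Math. Phys. 9 (1968), 267--278.
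\bibitem{Sy} G. S. Sylvester, Representations and inequalities for Ising model Ursell functions, Comm. Math. Phys. 42 (1975), 209--220.
\end{thebibliography}
\end{document}
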